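\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}

\title[Homological invariants of the asymptotic Hecke algebra]{Hochschild homology and $K$-theory of Braverman--Kazhdan's asymptotic Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\calclayout
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem{defn}{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cE}{{\mathcal E}}
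\newcommand{\bG}{{\mathbf G}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\St}{{\mathrm{St}}}
\newcommand{\Lot}{\otimes^{\mathbb L}}
\newcommand{\sr}{{\mathsf r}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field of any characteristic, with Hecke algebra $\cH(G)$ and Braverman--Kazhdan asymptotic Hecke algebra $\cJ(G)$. We show that the derived category of each Bernstein block of $\cH(G)$ has a semiorthogonal decomposition into the derived categories of the Harish-Chandra blocks of $\cJ(G)$. It follows that $\cH(G)\subset\cJ(G)$ induces isomorphisms on Hochschild homology, cyclic homology and algebraic $K$-theory in every degree. This extends Suzuki's theorem on cocenters to all degrees, and Dawydiak's theorem on inner forms of $\GL_n$ to all groups. We also show that the blocks of $\cJ(G)$ have finite global dimension, and we obtain an analogue of the cell filtration for the full Hecke algebra.
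\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ is a non-archimedean local field of arbitrary characteristic, $\bG$ is a connected reductive group over $F$, and $G=\bG(F)$. We write $\cH(G)$ for the complex Hecke algebra of $G$ and $\cC(G)$ for Harish-Chandra's Schwartz algebra.

Lusztig \cite{Lu} used the Kazhdan--Lusztig basis to attach an asymptotic algebra to each affine Hecke algebra. Braverman and Kazhdan \cite{BK} introduced a ring
\[
\cH(G)\subset\cJ(G)\subset\cC(G),
\]
cut out by a condition on the poles of Fourier transforms. For split $\bG$ its Iwahori-invariant part is Lusztig's algebra \cite{BK,BKK,Da-rigid}. Unlike $\cH(G)$, the ring $\cJ(G)$ is a direct sum of ideals $\cJ(G)^\fd$ indexed by the Harish-Chandra blocks $\fd$, that is, by the inertial classes of square-integrable representations of Levi subgroups.

The two rings are nevertheless known to share some invariants. At Iwahori level, Baum and Nistor \cite{BN} identified their periodic cyclic homology, and Bezrukavnikov, Braverman and Kazhdan \cite{BBK} identified their cocenters. Suzuki \cite[Theorem~1.1]{Su} proved the conjecture of \cite{BBK} that $HH_0(\cH(G))\to HH_0(\cJ(G))$ is bijective, for $F$ of characteristic zero, and asked about higher Hochschild homology. Dawydiak \cite[\S5.1]{Da-GL} recently answered this question for inner forms of $\GL_n$, using types to compute both sides. We answer it for all groups, and we show that the same comparison holds for every additive invariant.

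Fix a special maximal compact subgroup $K_0$. We call an open subgroup $K\subset K_0$ \emph{good} if the representations generated by their $K$-fixed vectors form a finite product of Bernstein blocks. There are arbitrarily small good subgroups. We write $\cH(G,K)$, $\cJ(G,K)$ and $\cC(G,K)$ for the subalgebras of $K$-biinvariant elements.

\begin{thm}\label{thm:main}
The inclusion $\cH(G)\subset\cJ(G)$ induces isomorphisms
\[
HH_n(\cH(G))\simeq HH_n(\cJ(G))\qquad\text{and}\qquad K_n(\cH(G))\simeq K_n(\cJ(G))
\]
for all $n$, and likewise on cyclic, negative cyclic and periodic cyclic homology. More generally, for every good subgroup $K$ and every additive invariant $E$ of dg categories, it induces an isomorphism
\[
E(\cH(G,K))\simeq E(\cJ(G,K))=\bigoplus_\fd E(\cJ(G,K)^\fd).
\]
\end{thm}

Additive invariants are recalled in \S\ref{sec:additive}. The last assertion says that $\cH(G,K)$ and $\cJ(G,K)$ have the same noncommutative motive.

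\begin{rmk}
Solleveld \cite{So-HH} computed $HH_*(\cH(G))$ and found that it splits along Harish-Chandra blocks. By Theorem~\ref{thm:main}, his formulas also compute $HH_*(\cJ(G))$. The theorem shows moreover that the algebraic $K$-groups of $\cH(G)$ split along Harish-Chandra blocks, with no need to invert any integer.
\end{rmk}

\begin{rmk}
For split $\bG$, an Iwahori subgroup is good. Hence an affine Hecke algebra with equal parameters $q$, where $q$ is a prime power, has the same additive invariants as Lusztig's asymptotic algebra, in every Dynkin type.
\end{rmk}

The argument of \cite{Su} rests on the trace Paley--Wiener theorem, which sees only degree zero. We compare derived categories instead. To each Harish-Chandra block $\fd$ we attach a real number $c(\fd)\geq0$, the norm of the real part of its cuspidal support (\S\ref{sec:blocks}). Fix a good $K$, list the blocks with nonzero $K$-fixed vectors as $\fd_1,\dots,\fd_r$ so that $c(\fd_1)\leq\dots\leq c(\fd_r)$, and put
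\[
H=\cH(G,K),\qquad J_i=\cJ(G,K)^{\fd_i},\qquad J=\cJ(G,K)=J_1\oplus\dots\oplus J_r.
\]
For a noetherian ring $R$, let $D^b(R)$ be the bounded derived category of finitely generated left $R$-modules.

\begin{thm}\label{thm:sod}
Each $J_i$ is a finite module over the center of $H$, and the following hold.
\begin{enumerate}[(a)]
\item Multiplication $J_i\Lot_HJ_i\to J_i$ is an isomorphism. If $i\neq j$ and $c(\fd_i)\leq c(\fd_j)$, then $J_j\Lot_HJ_i=0$.
\item Restriction $D^b(J_i)\to D^b(H)$ is fully faithful, and the global dimension of $J_i$ is at most that of $H$, which is finite.
\item There is a semiorthogonal decomposition
\[
D^b(H)=\big\langle D^b(J_r),\dots,D^b(J_1)\big\rangle.
\]
That is, these subcategories generate $D^b(H)$, and there are no nonzero morphisms from $D^b(J_i)$ to $D^b(J_j)$ when $i<j$.
\end{enumerate}
\end{thm}

Given Theorem~\ref{thm:sod}, restriction and induction yield maps
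\[
\bigoplus_iE(J_i)\xrightarrow{\ \mathrm{res}\ }E(H)\xrightarrow{\ \mathrm{ind}\ }\bigoplus_jE(J_j).
\]
The first is invertible by (c), and the composite is unitriangular by (a). So the second is invertible, which is Theorem~\ref{thm:main}.

The proof in \cite{BBK} uses the filtration of the Iwahori--Hecke algebra by two-sided cells. Our method produces a filtration of the same kind at every level.

\begin{thm}\label{thm:cells}
Let $H_i=H\cap(J_1\oplus\dots\oplus J_i)$. Then $0=H_0\subset H_1\subset\dots\subset H_r=H$ are idempotent two-sided ideals. Projection to $J_i$ identifies $H_i/H_{i-1}$ with a left ideal of $J_i$, and this left ideal is a projective generator of the category of $J_i$-modules.
\end{thm}

Several ingredients come from earlier work. The ordering of the blocks by $c$ and the ideals $H_i$ were used by Solleveld \cite{So-HP} to study periodic cyclic homology. Theorem~\ref{thm:sod}(a) is an algebraic counterpart of Meyer's theorem \cite{Me} on $\cH(G)\subset\cC(G)$, and we use his vanishing theorem for square-integrable representations. The proof of Theorem~\ref{thm:cells} follows the pattern of highest weight categories \cite{CPS}, which was brought to affine settings in \cite{KX,Ka}. Finiteness of $J_i$ and the classification of its simple modules are due to Suzuki \cite[\S4]{Su}. We reprove both, since we need a more precise local description and allow positive characteristic.

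In \S\ref{sec:prelim} we collect the facts we need about blocks, intertwining operators and standard modules. In \S\ref{sec:sl2} we illustrate the theorems for $\SL_2$. In \S\ref{sec:basic} we describe $J_i$ as the invariants of a finite group in an Azumaya algebra and compute its extensions with irreducible $H$-modules. The three theorems are proved in \S\ref{sec:sod}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The asymptotic Hecke algebra}

Fix a minimal parabolic subgroup $P_0$ with Levi factor $M_0$, such that $K_0$ is in good position relative to $M_0$. All Levi and parabolic subgroups below contain $M_0$. We represent the elements of $W_0=N_G(M_0)/M_0$ in $K_0$.

For a Levi subgroup $M$, let $\cP(M)$ be the set of parabolic subgroups with Levi factor $M$, let $A_M$ be the split component of the center, and let $\fa_M^*$ be the real span of the $F$-rational characters. Fix a $W_0$-invariant inner product on $\fa_0^*=\fa_{M_0}^*$. Then $\fa_M^*$ is the orthogonal complement of the roots of $M$, and restricting characters to $A_M$ corresponds to orthogonal projection.

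Let $\Psi(M)$ be the complex torus of unramified characters, $\Psi_u(M)$ its unitary part, and $M^1$ the intersection of their kernels. A smooth character $\omega$ of $M$ or $A_M$ has a real part $\re\omega\in\fa_M^*$. It depends only on $|\omega|$, and is normalized by $\re|\lambda|_F=\lambda$ for rational characters $\lambda$. For $\nu\in\fa_M^*$, let $e^\nu\in\Psi(M)$ be the $\mathbb R_{>0}$-valued character with real part $\nu$. We call $\chi\in\Psi(M)$ \emph{positive} for $P=MU$ if $(\re\chi,\alpha)\geq0$ for all roots $\alpha$ in $U$. Every $\chi$ is positive for some $P\in\cP(M)$.

Let $I_P$ and $r_P$ denote normalized induction and Jacquet restriction, and let $\bar P$ be the opposite of $P$. The functor $I_P$ has left adjoint $r_P$ and, by Bernstein's second adjointness, right adjoint $r_{\bar P}$ \cite{Be,Re}. All three are exact, so both adjunctions hold for $\Ext$ groups. By restricting functions to $K_0$, we realize all the representations $I_P(\sigma\otimes\chi)$, $\chi\in\Psi(M)$, on one vector space.

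\begin{defn}[\cite{BK}]
The algebra $\cJ(G)$ consists of those $f\in\cC(G)$ with the following property. For each $P=MU$ and each irreducible tempered representation $\sigma$ of $M$, the function $\chi\mapsto I_P(\sigma\otimes\chi)(f)$ on $\Psi_u(M)$ extends to a rational function on $\Psi(M)$ that is regular at all characters positive for $P$.
\end{defn}

Square-integrable representations will always be irreducible with unitary central character. It suffices to test the condition on square-integrable $\sigma$, because each irreducible tempered representation is a direct summand of one induced from a square-integrable representation.

\begin{rmk}
Our sign convention is that of \cite{Su,Da-GL}. In \cite{BK} the condition is imposed where $\chi^{-1}$ is positive. The anti-automorphism $f(g)\mapsto f(g^{-1})$ exchanges the two rings and preserves $\cH(G)$, so Theorem~\ref{thm:main} holds with either convention.
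\end{rmk}

\subsection{Bernstein and Harish-Chandra blocks}\label{sec:blocks}

From now on $K$ is a fixed good subgroup; such subgroups form a neighborhood basis of $1$ by \cite[\S3]{BD}. Taking $K$-fixed vectors identifies a direct factor of the category $\Rep(G)$ of smooth representations with the category of $H$-modules. We use this identification without comment. The center $Z$ of $H$ is a finitely generated $\C$-algebra, $H$ is a finite $Z$-module \cite{BD}, and $H$ has finite global dimension \cite[Theorem~29]{Be}.

The closed points of $\Spec Z$ are conjugacy classes of cuspidal pairs $(M_1,\rho)$. For such a point $\zeta$, let $\|\zeta\|$ be the norm of the real part of the central character of $\rho$. If $Z$ acts on $\pi$ by scalars, we write $\zeta(\pi)$ for the corresponding point.

A \emph{Harish-Chandra block} $\fd=[M,\delta]$ is a pair consisting of a Levi subgroup and a square-integrable representation of it, up to conjugacy and twisting by $\Psi_u(M)$. For $P\in\cP(M)$ put $c(\fd)=\|\zeta(I_P\delta)\|$. Since $\delta$ has unitary central character, the real part of its cuspidal support is orthogonal to $\fa_M^*$. Therefore
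\begin{equation}\label{eq:pyth}
\|\zeta(I_P(\delta\otimes\chi))\|^2=c(\fd)^2+\|\re\chi\|^2\qquad(\chi\in\Psi(M)).
\end{equation}
The morphism $\Psi(M)\to\Spec Z$, $\chi\mapsto\zeta(I_P(\delta\otimes\chi))$, is finite. Indeed, if $(M_1,\rho)$ is the cuspidal support of $\delta$, it is the composite of the homomorphism $\Psi(M)\to\Psi(M_1)$, which has finite kernel, with a finite map onto a component of $\Spec Z$.

\subsection{Intertwining operators}\label{sec:intertwining}

Let $\fd=[M,\delta]$ be one of the blocks $\fd_i$. Put $X=\Psi(M)$ and $X_u=\Psi_u(M)$, and let $X_P^+\subset X$ be the set of characters positive for $P\in\cP(M)$. Let $V_P$ be the finite-dimensional space $I_P(\delta\otimes\chi)^K$, which does not depend on $\chi$. For $f\in\cC(G,K)$ and $\chi\in X_u$, let $\hat f_P(\chi)\in\End V_P$ be the operator by which $f$ acts. If $f\in H$, then $\hat f_P$ is a regular function on $X$.

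Conjugation by the standard intertwining operator \cite[Th\'eor\`eme~IV.1.1]{Wa} is an isomorphism of $\C(X)$-algebras
\[
\theta_{P'|P}\colon\C(X)\otimes\End V_P\to\C(X)\otimes\End V_{P'}
\]
with the following properties.
\begin{enumerate}[label=(I\arabic*)]
\item It sends $\hat f_P$ to $\hat f_{P'}$ for $f\in H$. Since $I_P(\delta\otimes\chi)$ is generically irreducible \cite[\S IV.2]{Wa}, the $\hat f_P$ span $\C(X)\otimes\End V_P$ over $\C(X)$. Hence $\theta_{P''|P'}\theta_{P'|P}=\theta_{P''|P}$.
\item It is regular at every point of $X_u$ \cite[Lemme~V.3.1]{Wa}.
\item Suppose that $P$ and $P'$ are adjacent along the wall of a root $\alpha$ of $A_M$, and let $M_\alpha\supset M$ be the Levi subgroup with $\fa^*_{M_\alpha}=\fa_M^*\cap\alpha^\perp$. Then the intertwining operator is induced from $M_\alpha$ \cite[\S IV.1]{Wa}. So $\theta_{P'|P}$ is invariant under translation by the image of $\Psi(M_\alpha)$ in $X$.
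\end{enumerate}
Let $\cE$ be the algebra of families $\eta=(\eta_P)_{P\in\cP(M)}$ with $\eta_P\in\C(X)\otimes\End V_P$ and $\eta_{P'}=\theta_{P'|P}(\eta_P)$. Each map $\eta\mapsto\eta_P$ is an isomorphism.

The finite group
\[
\Gamma=\{(w,\psi)\in N_G(M)/M\ltimes X_u:\ w\delta\simeq\delta\otimes\psi\}
\]
acts on $X$ by $(w,\psi)\chi=\psi\cdot w\chi$. For $\gamma=(w,\psi)$, left translation gives an isomorphism $\ell_\gamma\colon V_P\to V_{wP}$ that is independent of $\chi$ and intertwines $I_P(\delta\otimes\chi)$ with $I_{wP}(\delta\otimes\gamma\chi)$. The formula
\begin{equation}\label{eq:action}
(\gamma\eta)_{wP}(\gamma\chi)=\ell_\gamma\,\eta_P(\chi)\,\ell_\gamma^{-1}
\end{equation}
defines an action of $\Gamma$ on $\cE$. By (I1), it is the unique semilinear action that fixes the image of $H$. By (I2), the compatibility condition and the action also make sense for families of smooth functions on $X_u$.

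\begin{thm}[Harish-Chandra; {\cite[Th\'eor\`emes~VIII.1.1 and VIII.1.2]{Wa}}]\label{thm:plancherel}
Only finitely many blocks have nonzero $K$-fixed vectors. The Fourier transform identifies $\cC(G,K)$ with the direct sum, over these blocks, of the algebras of $\Gamma$-invariant, $\theta$-compatible families of smooth functions $X_u\to\End V_P$.
\end{thm}

We also use that the Fourier transform is continuous for the $C^\infty$ topology, and that $H$ is dense in $\cC(G,K)$. The condition defining $\cJ(G)$ is imposed one block at a time, and is invariant under conjugation and unitary twists of $(M,\delta)$. So $J$ is the direct sum of its blocks $J^\fd=\cJ(G,K)^\fd$, and
\begin{equation}\label{eq:JB}
J^\fd=B^\Gamma,\qquad\text{where}\quad B=\{\eta\in\cE:\ \eta_P\text{ is regular on }X_P^+\text{ for all }P\in\cP(M)\}.
\end{equation}
Here $B$ is $\Gamma$-stable by \eqref{eq:action}, since $\gamma X_P^+=X_{wP}^+$. Averaging over $\Gamma$ shows that $J^\fd$ is a direct summand of $B$ as a $J^\fd$-bimodule.

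\subsection{Standard modules}

Let $\tau$ be a finite length representation of $M$ and let $\mu\in\fa_M^*$. We write $\tau_\mu$ for the sum of the generalized eigenspaces of $A_M$ whose eigencharacters have real part $\mu$. It is a direct summand of $\tau$, and we call $\mu$ an \emph{exponent} of $\tau$ if $\tau_\mu\neq0$. If $\sigma$ is irreducible and tempered and $P=MU$, then:
\begin{enumerate}[label=(T\arabic*)]
\item the exponents of $r_P\sigma$ are nonnegative combinations of the projections to $\fa_M^*$ of the roots in $U$ (Casselman's criterion, \cite[\S III.2]{Wa});
\item the composition factors of $(r_P\sigma)_0$ are tempered \cite[\S III.3]{Wa}.
\end{enumerate}

For dominant $\nu\in\fa_0^*$, let $Q_\nu=L_\nu U_\nu$ be the standard parabolic subgroup such that the roots of $L_\nu$ are those orthogonal to $\nu$. A \emph{standard module} is a representation $I_{Q_\nu}(\sigma\otimes e^\nu)$, with $\sigma$ an irreducible tempered representation of $L_\nu$. By the Langlands classification \cite[\S VII.4]{Re}, it has a unique irreducible quotient $\pi$, and each irreducible $\pi$ arises from a unique pair $(\nu,\sigma)$. The representation $\sigma$ is a summand of one induced from a square-integrable pair $(M,\delta)$, which is unique up to conjugacy \cite[Proposition~III.4.1]{Wa}. We put
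\[
\nu(\pi)=\nu,\qquad\fd(\pi)=[M,\delta],\qquad c(\pi)=c(\fd(\pi)),
\]
and call $\fd(\pi)$ the block of $\pi$ and of its standard module. By \eqref{eq:pyth},
\begin{equation}\label{eq:pyth2}
\|\zeta(\pi)\|^2=c(\pi)^2+\|\nu(\pi)\|^2.
\end{equation}

Suppose that $P=MU$ is standard and $x\in X_P^+$. Write $x=x_0e^\mu$ with $x_0$ unitary. Then $\mu$ is dominant, $P\subset Q_\mu$, and
\[
I_P(\delta\otimes x)=I_{Q_\mu}\big(I_{P\cap L_\mu}^{L_\mu}(\delta\otimes x_0)\otimes e^\mu\big).
\]
Thus $I_P(\delta\otimes x)$ is a direct sum of standard modules of block $[M,\delta]$. Every standard module occurs in such a sum.

For dominant $\mu$ and $\pi$ of finite length, put $\sr_\mu\pi=(r_{\bar Q_\mu}\pi)_\mu$. The functor $\sr_\mu$ is exact. The next lemma is a form of the exponent estimate behind the Langlands classification (compare \cite[\S XI.2]{BW}).

\begin{lemma}\label{lem:leading}
Let $\mu,\nu$ be dominant with $\|\mu\|\geq\|\nu\|$, and let $\sigma$ be an irreducible tempered representation of $L_\nu$. Then $\sr_\mu I_{Q_\nu}(\sigma\otimes e^\nu)$ is zero if $\mu\neq\nu$, and is isomorphic to $\sigma\otimes e^\nu$ if $\mu=\nu$.
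\end{lemma}

\begin{proof}
By the geometric lemma \cite[2.12]{BZ}, the representation $r_{\bar Q_\mu}I_{Q_\nu}(\sigma\otimes e^\nu)$ is glued from the pieces
\[
I^{L_\mu}_{L_\mu\cap wQ_\nu}\;r^{wL_\nu}_{wL_\nu\cap\bar Q_\mu}\big(w\sigma\otimes e^{w\nu}\big),\qquad w\in W_{L_\mu}\backslash W_0/W_{L_\nu},
\]
where $W_L$ is the Weyl group of $L$. By (T1), each exponent of this piece is the projection to $\fa^*_{L_\mu}$ of a vector $w\nu+\beta$, with $\beta$ a nonnegative combination of roots in $\bar U_\mu$. If the exponent is $\mu$, then
\[
\|\mu\|^2=(\mu,w\nu+\beta)\leq(\mu,w\nu).
\]
Hence $\|\mu-w\nu\|^2\leq\|\nu\|^2-\|\mu\|^2\leq0$, so $\mu=w\nu$. Both $\mu$ and $\nu$ are dominant, so $\mu=\nu$ and $w\in W_{L_\nu}$. The piece indexed by this double coset is $\sigma\otimes e^\nu$.
\end{proof}

\begin{cor}\label{cor:factors}
Let $S=I_{Q_\nu}(\sigma\otimes e^\nu)$ be a standard module with irreducible quotient $\pi$, and let $\nabla=I_{\bar Q_\nu}(\sigma\otimes e^\nu)$. Then $\pi$ embeds in $\nabla$. Every composition factor $\pi'$ of $\ker(S\to\pi)$ or of $\nabla/\pi$ satisfies $c(\pi')>c(\pi)$.
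\end{cor}

\begin{proof}
By second adjointness, $\sr_{\nu(\pi')}\pi'\neq0$ for every irreducible $\pi'$. So Lemma~\ref{lem:leading} gives $\sr_\nu\pi=\sigma\otimes e^\nu$, and shows that $\sr_\mu$ kills $\ker(S\to\pi)$ whenever $\|\mu\|\geq\|\nu\|$. The composition factors $\pi'$ of this kernel therefore have $\|\nu(\pi')\|<\|\nu\|$. As $\zeta(\pi')=\zeta(\pi)$, equation \eqref{eq:pyth2} gives $c(\pi')>c(\pi)$. Frobenius reciprocity embeds $\pi$ in $\nabla$, and $\nabla$ has the same composition factors as $S$ \cite[Lemma~5.4]{BDK}.
\end{proof}

\subsection{Two homological lemmas}

Let $T$ be the connected center of $M$ and $\omega$ a unitary character of $T$. Let $\Ext_{M,\omega}$ denote extensions in the category of smooth representations on which $T$ acts by $\omega$. Meyer's theorem \cite[Theorem~41]{Me}, valid in every characteristic, states that
\begin{equation}\label{eq:meyer}
\Ext^n_{M,\omega}(\delta,\tau)=0\qquad(n>0)
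\end{equation}
whenever $\delta$ and $\tau$ are irreducible tempered objects of this category and $\delta$ is square-integrable. See \cite{OS} for the extensions between arbitrary irreducible tempered representations.

Let $M$ act on $\cO(X)=\C[M/M^1]$ through the universal unramified character.

\begin{lemma}\label{lem:meyer}
Let $\delta$ be square-integrable. Let $\tau$ be a finite length representation of $M$ whose composition factors are unramified twists of tempered representations. Then $\Ext^n_M(\delta\otimes\cO(X),\tau)=0$ for $n>0$.
\end{lemma}

\begin{proof}
The representation $\delta\otimes\cO(X)$ is compactly induced from $\delta|_{M^1}$, so the group in question is $\Ext^n_{M^1}(\delta,\tau)$. We may therefore assume that $\tau$ is irreducible and tempered. The subgroup $T\cap M^1$ is compact and central, so the group vanishes unless the central characters of $\delta$ and $\tau$ agree on it. In that case, after a unitary unramified twist of $\delta$, they have the same restriction $\omega$ to $T$.

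Restriction identifies the representations of $M^1T$ on which $T$ acts by $\omega$ with a direct factor of $\Rep(M^1)$. Since $M^1T$ has finite index in $M$, Shapiro's lemma gives
\[
\Ext^n_{M^1}(\delta,\tau)=\bigoplus_\chi\Ext^n_{M,\omega}(\delta\otimes\chi,\tau),
\]
where $\chi$ runs over the characters of $M/M^1T$. Now apply \eqref{eq:meyer}.
\end{proof}

\begin{lemma}\label{lem:nakayama}
Let $R$ be a $Z$-algebra that is finite as a $Z$-module, and let $C\in D^b(R)$. If $\RHom_R(C,S)=0$ for all simple $R$-modules $S$, then $C=0$. If $\RHom_R(C,S)$ is concentrated in degree $0$ for all simple $S$, then $C$ is a projective module placed in degree $0$.
\end{lemma}

\begin{proof}
Both conclusions can be checked after completing at each maximal ideal of $Z$. The completion of $R$ is semiperfect, so the completion of $C$ has a minimal projective resolution $P^\bullet$. For each simple module $S$ supported at the chosen point, $\Ext^n_R(C,S)=\Hom(P^{-n},S)$. Both assertions follow.
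\end{proof}

\section{An explicit description when $\bG=\SL_2$}\label{sec:sl2}

This section is an illustration and is not used later. Let $\bG=\SL_2$ and let $K$ be an Iwahori subgroup. There are two blocks: the unramified principal series $\fd_1$ and the Steinberg representation $\fd_2$. The algebra $H$ is freely generated by the idempotents of the two maximal compact subgroups containing $K$. Put $R=\C[t]$ and send these idempotents to
\[
\begin{pmatrix}0&0\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1-t&1\\t(1-t)&t\end{pmatrix}.
\]
In these coordinates the algebras are
\[
H=\begin{pmatrix}R&R\\t(1-t)R&R\end{pmatrix},\qquad J_1=\begin{pmatrix}R&R\\tR&R\end{pmatrix},\qquad J_2=\C.
\]
The map $H\to J_2$ evaluates the upper left entry at $t=1$. The completion of $J_1$ at $t=0$ is the example in \cite[\S4.2]{Su}.

Locally on $\Spec R$, each column of $J_1$ is isomorphic to a column of $H$. So $J_1$ is a projective $H$-module. It has no Steinberg quotient, and thus $\RHom_H(J_1,\St)=0$. In the other direction, the nonsplit sequence
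\[
0\to(1-t)\begin{pmatrix}R\\tR\end{pmatrix}\to\begin{pmatrix}R\\t(1-t)R\end{pmatrix}\to\St\to0
\]
shows that $\Ext^1_H(\St,J_1)\neq0$. So the decomposition of Theorem~\ref{thm:sod} is not orthogonal. The ideal of Theorem~\ref{thm:cells} is $H_1=J_1\cdot\mathrm{diag}(1-t,1)$, which is free of rank one over $J_1$.

\section{Structure of the asymptotic Hecke algebra}\label{sec:basic}

We keep the notation of \S\ref{sec:intertwining}.

\subsection{Local structure and finiteness}

The sets $X_P^+$ are not Zariski open, so it is not immediate that the conditions in \eqref{eq:JB} define a coherent sheaf. We show that they do.

\begin{prop}\label{prop:azumaya}
The algebra $B$ is a finitely generated $\cO(X)$-module. For $x\in X_P^+$, the map $\eta\mapsto\eta_P$ identifies the localization $B_x$ with $\cO_{X,x}\otimes\End V_P$. In particular, $B$ and $J^\fd$ are finite $Z$-modules.
\end{prop}

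\begin{proof}
We first claim that $\theta_{P'|P}$ has no pole along a prime divisor $D$ that meets both $X_P^+$ and $X_{P'}^+$. Suppose that it has one, and choose a minimal gallery from $P$ to $P'$. By (I1), there is an adjacent pair $P_1,P_2$ in the gallery such that $\theta_{P_2|P_1}$ has a pole along $D$. By minimality, the wall between them belongs to a root $\alpha$ of $A_M$ that is positive for $P$ and negative for $P'$.

Let $Y\subset X$ be the image of $\Psi(M_\alpha)$, a subtorus of codimension one. By (I3), $Y$ preserves the polar locus of $\theta_{P_2|P_1}$. Being connected, it preserves $D$. So $D$ is a coset of $Y$, and $(\re\chi,\alpha)$ is constant for $\chi\in D$. This constant is zero, because $D$ meets both $X_P^+$ and $X_{P'}^+$. Thus for $\chi\in D$ we have $e^{\re\chi}\in Y$, and $D$ contains the unitary character $\chi e^{-\re\chi}$. This contradicts (I2), and the claim follows.

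Now consider the finitely many prime divisors along which at least one of the maps $\theta_{P''|P'}$ has a pole. Let $\Omega_P$ be the complement in $X$ of the union of those that do not meet $X_P^+$. It is Zariski open and contains $X_P^+$, so the $\Omega_P$ cover $X$. By the claim, $\theta_{P'|P}$ and its inverse $\theta_{P|P'}$ are regular on $\Omega_P\cap\Omega_{P'}$. The sheaves $\cO_{\Omega_P}\otimes\End V_P$ therefore glue to a locally free sheaf of algebras on $X$ with generic fiber $\cE$.

The stalk of this sheaf at $x\in X_P^+$ consists of those $\eta\in\cE$ for which $\eta_P$ is regular at $x$. So its ring of global sections is $B$. Since $X$ is affine, the first two assertions follow. Finally, $Z$ acts on $B$ through the finite homomorphism $Z\to\cO(X)$ of \S\ref{sec:blocks}, and $J^\fd$ is a $Z$-submodule of $B$.
\end{proof}

\subsection{Simple modules}

A \emph{triple} in the block $\fd$ is a tuple $\xi=(P,\delta,x)$, where $(M,\delta)$ is any representative of $\fd$, $P\in\cP(M)$ and $x\in X_P^+$. Let $\fm_x\subset\cO(X)$ be the maximal ideal of $x$. For $k\geq1$ put
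\[
S_k(\xi)=I_P\big(\delta\otimes\cO(X)/\fm_x^k\big)^K=\cO(X)/\fm_x^k\otimes V_P.
\]
An element $f\in J$ acts on $S_k(\xi)$ through the Taylor expansion of $\hat f_P$ at $x$. This extends the action of $H$. By Proposition~\ref{prop:azumaya},
\begin{equation}\label{eq:jets}
B/\fm_x^kB\simeq S_k(\xi)^{\oplus\dim V_P}
\end{equation}
as left $J$-modules. Conjugating $\xi$ by $W_0$ does not change the $J$-module $S_k(\xi)$: left translation intertwines the Fourier transforms on unitary characters, and hence their rational extensions.

\begin{lemma}\label{lem:linear}
Let $\xi=(P,\delta,x)$ and $\xi'=(P',\delta',x')$ be triples with $\|\re x\|\geq\|\re x'\|$. Then every $H$-linear map $\phi\colon S_k(\xi)\to S_1(\xi')$ is $J$-linear.
\end{lemma}

\begin{proof}
After conjugating, we may assume that $P$ and $P'$ are standard. Write $x=x_0e^\mu$ and $x'=x_0'e^\nu$ with $x_0,x_0'$ unitary. Put
\[
\Sigma=I^{L_\mu}_{P\cap L_\mu}\big(\delta\otimes\cO(X)/\fm_{x_0}^k\big),\qquad\Sigma'=I^{L_\nu}_{P'\cap L_\nu}(\delta'\otimes x_0').
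\]
Then $S_k(\xi)=I_{Q_\mu}(\Sigma\otimes e^\mu)$ and $S_1(\xi')=I_{Q_\nu}(\Sigma'\otimes e^\nu)$. The only exponent of $\Sigma$ is $0$, and $\Sigma'$ is a direct sum of irreducible tempered representations. Second adjointness gives
\[
\Hom_H(S_k(\xi),S_1(\xi'))=\Hom_{L_\mu}\big(\Sigma\otimes e^\mu,\ \sr_\mu S_1(\xi')\big).
\]
By Lemma~\ref{lem:leading} this is zero unless $\mu=\nu$. So assume $\mu=\nu$, and put $Q=Q_\mu$ and $L=L_\mu$. The same lemma shows that the space above has the same finite dimension as $\Hom_L(\Sigma,\Sigma')$. Since $I_Q$ is faithful, $\phi$ is induced from an $L$-map $\Sigma\to\Sigma'$.

It follows that, for every $\chi\in\Psi(L)$, the same linear map $\phi$ is $H$-linear as a map
\[
I_Q(\Sigma\otimes\chi)^K\to I_Q(\Sigma'\otimes\chi)^K.
\]
Let $f\in J$. Let $u_f(\chi)$ be the operator on the source given by the Taylor expansion of $\hat f_P$ at $x_0\chi$, and let $u_f'(\chi)=\hat f_{P'}(x_0'\chi)$ be the operator on the target. Both are rational functions of $\chi\in\Psi(L)$, regular on $\Psi_u(L)$ and at $e^\mu$. We must show that the identity
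\begin{equation}\label{eq:commute}
\phi\,u_f(\chi)=u_f'(\chi)\,\phi
\end{equation}
holds at $\chi=e^\mu$.

Choose $f_m\in H$ converging to $f$ in $\cC(G,K)$. Their Fourier transforms converge to that of $f$, with all derivatives, on the unitary characters. The Taylor coefficients of a holomorphic function at a point of $X_u$ are given by its derivatives along $X_u$. So for unitary $\chi$ we have $u_{f_m}(\chi)\to u_f(\chi)$ and $u'_{f_m}(\chi)\to u'_f(\chi)$. As \eqref{eq:commute} holds for each $f_m$, it holds for $f$ on $\Psi_u(L)$. This set is Zariski dense in $\Psi(L)$, so \eqref{eq:commute} also holds at $e^\mu$.
\end{proof}

The following classification is Suzuki's \cite[\S4.2]{Su} in characteristic zero.

\begin{prop}\label{prop:simples}
The simple $J^\fd$-modules are the indecomposable summands of the modules $S_1(\xi)$, where $\xi$ runs over the triples in $\fd$. Their restrictions to $H$ are exactly the standard modules of block $\fd$.
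\end{prop}

\begin{proof}
The map $B\to\prod_{y\in\Gamma x}B/\fm_yB$ is surjective and $\Gamma$-equivariant. Taking invariants, we see that the image of $J^\fd$ in $B/\fm_xB=\End V_P$ is the subalgebra fixed by the stabilizer of $x$. This is the commutant of a projective representation of a finite group, so it is semisimple. Thus $S_1(\xi)$ is a semisimple $J^\fd$-module.

Let $S$ be a simple $J^\fd$-module. It is finite-dimensional by Proposition~\ref{prop:azumaya}. Since $J^\fd$ is a bimodule summand of $B$, it embeds in the finite-dimensional $B$-module $B\otimes_{J^\fd}S$. The simple $B$-modules are the $S_1(\xi)$, again by Proposition~\ref{prop:azumaya}. So $S$ is a summand of one of them.

By Lemma~\ref{lem:linear}, $\End_H S_1(\xi)=\End_JS_1(\xi)$. Hence $S_1(\xi)$ has the same indecomposable summands over $H$ and over $J$. Over $H$ they are standard modules of block $\fd$, and all such standard modules occur as $\xi$ varies.
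\end{proof}

\begin{cor}\label{cor:hom}
If $S$ is a simple $J^\fd$-module, then every $H$-linear map $J^\fd\to S$ is $J^\fd$-linear.
\end{cor}

\begin{proof}
Since $J^\fd$ is a summand of $B$ and $S$ is a summand of some $S_1(\xi')$, it suffices to treat $H$-linear maps $\phi\colon B\to S_1(\xi')$. These form a finite-dimensional $\cO(X)$-module. So we may assume that $\phi$ is nonzero and is killed by $\fm_x^k$ for some $x$ and $k$.

By \eqref{eq:jets}, $\phi$ then factors through a sum of copies of $S_k(\xi)$, where $\xi=(P,\delta,x)$. As $\phi\neq0$, we have $\zeta(S_1(\xi))=\zeta(S_1(\xi'))$. Both triples lie in $\fd$, so $\|\re x\|=\|\re x'\|$ by \eqref{eq:pyth}. Now apply Lemma~\ref{lem:linear}.
\end{proof}

\subsection{Extensions}

\begin{prop}\label{prop:ext}
Let $\pi$ be an irreducible $H$-module.
\begin{enumerate}[(a)]
\item If $\fd(\pi)\neq\fd$, then $\Hom_H(J^\fd,\pi)=0$.
\item If $c(\pi)\geq c(\fd)$, then $\Ext^n_H(J^\fd,\pi)=0$ for all $n>0$.
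\end{enumerate}
\end{prop}

\begin{proof}
It suffices to prove both statements with $B$ in place of its summand $J^\fd$. The groups $\Ext^n_H(B,\pi)$ are finite-dimensional $\cO(X)$-modules.

(a) If $\Hom_H(B,\pi)\neq0$, it contains a nonzero element killed by some $\fm_x$. By \eqref{eq:jets}, $\pi$ is then a quotient of some $S_1(\xi)$, and hence of a standard module of block $\fd$. So $\fd(\pi)=\fd$.

(b) Fix $n>0$ and $x\in X$. We show that the localization $\Ext^n_H(B,\pi)_x$ vanishes. Choose $P$ with $x\in X_P^+$, and regard $B_P=\cO(X)\otimes\End V_P$ as a subalgebra of $\cE$. By Proposition~\ref{prop:azumaya}, the quotients of $B$ and $B_P$ by $B\cap B_P$ are killed by a function that does not vanish at $x$. Hence
\[
\Ext^n_H(B,\pi)_x\simeq\Ext^n_H(B_P,\pi)_x.
\]
As an $(H,\cO(X))$-bimodule, $B_P$ is a sum of copies of $I_P(\delta\otimes\cO(X))^K$. So we must show that
\begin{equation}\label{eq:localext}
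\Ext^n_G\big(I_P(\delta\otimes\cO(X)),\pi\big)_x=\Ext^n_M\big(\delta\otimes\cO(X),r_{\bar P}\pi\big)_x
\end{equation}
is zero. After conjugating we may assume that $P$ is standard. Put $\mu=\re x$ and $L=L_\mu$.

The center $Z$ acts on \eqref{eq:localext} both through $Z\to\cO(X)$ and through $\zeta(\pi)$. So we may assume that $\zeta(\pi)=\zeta(I_P(\delta\otimes x))$. Then \eqref{eq:pyth}, \eqref{eq:pyth2} and the hypothesis on $c(\pi)$ give
\begin{equation}\label{eq:norm}
\|\nu(\pi)\|\leq\|\mu\|.
\end{equation}

Similarly, each $a\in A_M$ acts on the right side of \eqref{eq:localext} in the same way through either argument. On $\delta\otimes\cO(X)$ it acts by a function whose value at $x$ has absolute value $e^\mu(a)$. So only the summand $(r_{\bar P}\pi)_\mu$ contributes. Since $\mu\in\fa_L^*$, transitivity of Jacquet functors gives
\[
(r_{\bar P}\pi)_\mu=\big(r^L_{\bar P\cap L}\,\sr_\mu\pi\big)_\mu.
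\]
The representation $\pi$ is a quotient of its standard module. By \eqref{eq:norm} and Lemma~\ref{lem:leading}, $\sr_\mu\pi$ is therefore either zero or of the form $\sigma\otimes e^\mu$, with $\sigma$ irreducible and tempered. In the second case
\[
(r_{\bar P}\pi)_\mu=\big(r^L_{\bar P\cap L}\sigma\big)_0\otimes e^\mu,
\]
whose composition factors are twists of tempered representations by (T2). In both cases \eqref{eq:localext} vanishes by Lemma~\ref{lem:meyer}.
\end{proof}

\section{The semiorthogonal decomposition and its consequences}\label{sec:sod}

We write $c_i=c(\fd_i)$. Propositions~\ref{prop:azumaya} and~\ref{prop:ext} show that $J_i$ is a finite $Z$-module, and that for irreducible $\pi$,
\begin{equation}\label{eq:vanish}
\RHom_H(J_i,\pi)=0\qquad\text{if } c(\pi)\geq c_i\text{ and }\fd(\pi)\neq\fd_i.
\end{equation}
Since $H$ is noetherian of finite global dimension, $J_j\Lot_H-$ maps $D^b(H)$ to $D^b(J_j)$. It is left adjoint to restriction.

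\subsection{The decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:sod}]
(a) Suppose that $c_i\leq c_j$, and let $S$ be a simple $J_j$-module. Adjunction gives
\[
\RHom_{J_j}(J_j\Lot_HJ_i,S)=\RHom_H(J_i,S).
\]
By Proposition~\ref{prop:simples} and Corollary~\ref{cor:factors}, one $H$-composition factor of $S$ has block $\fd_j$, and all the others satisfy $c(\pi)>c_j$. If $i\neq j$, the right side therefore vanishes by \eqref{eq:vanish}. So $J_j\Lot_HJ_i=0$ by Lemma~\ref{lem:nakayama}.

Now let $i=j$. By Proposition~\ref{prop:ext}(b) and Corollary~\ref{cor:hom}, the natural map
\[
\RHom_{J_i}(J_i,S)\to\RHom_H(J_i,S)
\]
is an isomorphism. This map is obtained by applying $\RHom_{J_i}(-,S)$ to the multiplication map $J_i\Lot_HJ_i\to J_i$. The cone of multiplication thus vanishes by Lemma~\ref{lem:nakayama}.

(b) For any complex $N$ of $J_i$-modules, (a) shows that the counit
\[
J_i\Lot_HN=(J_i\Lot_HJ_i)\Lot_{J_i}N\to N
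\]
is an isomorphism. So restriction is fully faithful. In particular $\Ext^n_{J_i}(N,N')=\Ext^n_H(N,N')$ for all $J_i$-modules $N$ and $N'$, which bounds the global dimension.

(c) If $i<j$ and $N\in D^b(J_i)$, then $J_j\Lot_HN=0$ by (a). By adjunction there are no nonzero morphisms from $N$ to $D^b(J_j)$.

To prove generation, let $N\in D^b(H)$. Put $N_r=N$, and define objects by descending induction through the exact triangles
\begin{equation}\label{eq:tower}
N_{i-1}\to N_i\to C_i=J_i\Lot_HN_i,
\end{equation}
in which the second map is the unit. Applying $J_j\Lot_H-$ for $j\geq i$ and using (a), we find inductively that $J_j\Lot_HN_{i-1}=0$ for all $j\geq i$. In particular $J_j\Lot_HN_0=0$ for all $j$.

By Proposition~\ref{prop:simples}, it follows that $\RHom_H(N_0,S)=0$ for every standard module $S$. Corollary~\ref{cor:factors} and descending induction on $c(\pi)$, which takes finitely many values, give $\RHom_H(N_0,\pi)=0$ for every irreducible $\pi$. So $N_0=0$ by Lemma~\ref{lem:nakayama}. Thus $N$ is an iterated extension of the objects $C_i\in D^b(J_i)$.
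\end{proof}

\subsection{The cell filtration}

\begin{lemma}\label{lem:costandard}
Let $S=I_{Q_\nu}(\sigma\otimes e^\nu)$ be a standard module of block $\fd_i$, and let $\nabla=I_{\bar Q_\nu}(\sigma\otimes e^\nu)$. Then $\RHom_H(J_j,\nabla)=0$ for all $j\neq i$.
\end{lemma}

\begin{proof}
If $c_j\leq c_i$, this follows from Corollary~\ref{cor:factors} and \eqref{eq:vanish}. Suppose that $c_j>c_i$, and let $S'$ be a simple $J_j$-module. It is a standard module, say with parameter $\nu'$. Frobenius reciprocity and the action of $A_{L_\nu}$ give
\[
\RHom_H(S',\nabla)=\RHom_{L_\nu}(\sr_\nu S',\sigma\otimes e^\nu).
\]
If $\zeta(S')\neq\zeta(\nabla)$, the left side vanishes. Otherwise $\|\nu'\|<\|\nu\|$ by \eqref{eq:pyth2}, and the right side vanishes by Lemma~\ref{lem:leading}.

Now $N=\RHom_H(J_j,\nabla)$ is a bounded complex of left $J_j$-modules with finite-dimensional cohomology. We have just shown that $\RHom_{J_j}(S',N)=\RHom_H(S',\nabla)$ vanishes for all simple $S'$. If $N$ were nonzero, its lowest cohomology would have a simple submodule, which contradicts this vanishing.
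\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cells}]
Form the tower \eqref{eq:tower} for the left module $N=H$. Each $C_i$ is a perfect complex of $J_i$-modules by Theorem~\ref{thm:sod}(b).

\emph{Step 1: $C_i$ is a projective generator.} Let $S$ be a simple $J_i$-module, with $\nabla$ as in Lemma~\ref{lem:costandard}. By Corollary~\ref{cor:factors}, there is a map $S\to\nabla$ whose kernel and cokernel have only composition factors with $c(\pi)>c_i$. Therefore
\[
\RHom_{J_i}(C_i,S)=\RHom_H(C_i,S)\simeq\RHom_H(C_i,\nabla)\simeq\RHom_H(H,\nabla)=\nabla.
\]
The first step uses full faithfulness and the second uses \eqref{eq:vanish}. The third holds because $\RHom_H(C_j,\nabla)=0$ for $j\neq i$, by Lemma~\ref{lem:costandard}.

By Lemma~\ref{lem:nakayama}, $C_i$ is a finitely generated projective $J_i$-module in degree $0$. It maps onto every simple module, so it is a generator. The triangles \eqref{eq:tower} are now short exact sequences. Thus $0=N_0\subset\dots\subset N_r=H$ is a chain of left ideals with $N_i/N_{i-1}=C_i$.

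\emph{Step 2: $N_i=H_i$.} Let $p_j\colon H\to J_j$ be the projection. Semiorthogonality gives $\Hom_H(N_{j-1},J_j)=0$, so $p_j(N_{j-1})=0$. Hence $N_i\subset H_i$ for all $i$, and $p_j$ induces a map $\bar p_j\colon C_j\to J_j$. This is the $J_j$-linear map obtained by applying $J_j\otimes_H-$ to $N_j\subset H$. Its kernel is thus $\Tor_1^H(J_j,H/N_j)$.

The module $H/N_j$ is filtered by the $C_k$ with $k>j$. If $c_k=c_j$, then $J_j\Lot_HC_k=0$ by Theorem~\ref{thm:sod}(a). Suppose that $c_k>c_j$, and let $X_k$ and $X_j$ be the tori of the two blocks. The image of $X_k$ in $\Spec Z$ is closed, and by \eqref{eq:pyth} it misses the images of the unitary points of $X_j$. So some $z_k\in Z$ maps to zero in $\cO(X_k)$ but not in $\cO(X_j)$. This element kills $C_k$.

The product $z$ of these elements $z_k$ kills $\ker\bar p_j$. On the other hand, $z$ is nonzero in the domain $\cO(X_j)$. So it acts injectively on $J_j\subset\cE$, and hence on the projective module $C_j$. Therefore $\bar p_j$ is injective.

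It follows that an element of $N_j\smallsetminus N_{j-1}$ has nonzero image under $p_j$, so it does not lie in $H_{j-1}$. This proves $N_i=H_i$, and shows that $H_i/H_{i-1}=C_i$ embeds in $J_i$ as a left ideal.

\emph{Step 3: $H_i$ is idempotent.} The ideal $H_i$ is two-sided by its definition. By Proposition~\ref{prop:ext}(a), every simple quotient of the $H$-module $C_j$ has block $\fd_j$. So the simple quotients of $H_i$ have blocks $\fd_j$ with $j\leq i$, while those of $H/H_i$ have blocks $\fd_j$ with $j>i$. A simple quotient of $H_i/H_i^2$ would be of both kinds. Hence $H_i=H_i^2$.
\end{proof}

\subsection{Additive invariants}\label{sec:additive}

We recall the following from \cite[Chapter~2]{Ta}. An \emph{additive invariant} is a functor $E$ from small dg categories over $\C$ to an additive category, with two properties. It inverts Morita equivalences. And for each semiorthogonal decomposition $\mathcal D=\langle\mathcal D',\mathcal D''\rangle$ of a pretriangulated dg category, the inclusions induce an isomorphism $E(\mathcal D')\oplus E(\mathcal D'')\simeq E(\mathcal D)$. Examples include Hochschild homology, nonconnective algebraic $K$-theory and topological Hochschild homology.

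For a unital algebra $R$ one has $E(R)=E(\Perf R)$, where $\Perf R$ is the dg category of perfect complexes. A complex of $(R',R)$-bimodules that is perfect over $R'$ induces a map $E(R)\to E(R')$. This map depends only on the quasi-isomorphism class of the complex, and derived tensor product corresponds to composition.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algebras $H$ and $J_i$ are noetherian of finite global dimension, so their bounded derived categories consist of perfect complexes. Let $\mathrm{res}_i\colon E(J_i)\to E(H)$ be induced by the $(H,J_i)$-bimodule $J_i$. By Theorem~\ref{thm:sod}(b) and (c), the map
\[
\mathrm{res}=(\mathrm{res}_i)_i\colon\bigoplus_iE(J_i)\to E(H)
\]
is an isomorphism.

The inclusion $H\subset J$ induces $\mathrm{ind}\colon E(H)\to E(J)=\bigoplus_jE(J_j)$, whose $j$-th component is given by the $(J_j,H)$-bimodule $J_j$. So the $(j,i)$ entry of $\mathrm{ind}\circ\mathrm{res}$ is induced by $J_j\Lot_HJ_i$. By Theorem~\ref{thm:sod}(a), this entry is the identity for $i=j$ and zero for $i<j$. Hence $\mathrm{ind}\circ\mathrm{res}$ is invertible, and so is $\mathrm{ind}$. This proves the assertion for good $K$.

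The algebras $\cH(G)$ and $\cJ(G)$ have local units. They are the filtered unions of their corners $\cH(G,K)$ and $\cJ(G,K)$, with $K$ good. Hochschild homology and algebraic $K$-theory commute with such unions, which gives the isomorphisms on $HH_n$ and $K_n$. Finally, a map of mixed complexes that is an isomorphism on Hochschild homology is also an isomorphism on cyclic, negative cyclic and periodic cyclic homology \cite[\S\S2.5, 5.1]{Lo}.
\end{proof}

\end{document}
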